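\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}

\title[Critical SQG on Lipschitz domains]{Global well-posedness for the critical quasi-geostrophic equation on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critical surface quasi-geostrophic equation generated by the Dirichlet Laplacian is globally well posed, for data of any size, on every bounded Lipschitz domain of the plane. The solution is H\"older continuous up to the boundary, classical inside, and unique among all Leray--Hopf solutions. On such domains the $L^\infty$ gradient estimate for the heat semigroup can fail, and the velocity can be unbounded. We replace that estimate by a bilinear estimate for Jacobians, and combine it with two maximum principles.
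\end{abstract}

\maketitle

\section{Introduction}

Product estimates in spaces generated by the Dirichlet Laplacian $\cH$ are wanted mainly as a tool for nonlinear equations on domains. Iwabuchi, Matsuyama and Taniguchi \cite{IMT} obtained such estimates in Besov spaces of regularity between $0$ and $2$, for all integrability exponents, under the hypothesis
\begin{equation}\label{grad}
\|\nabla e^{-t\cH}\|_{L^\infty(\Omega)\to L^\infty(\Omega)}\le Ct^{-1/2}.
\end{equation}
This hypothesis holds in smooth bounded domains, but it fails in a polygon with a reentrant corner. In this paper we solve, without \eqref{grad}, an equation in which $\cH$ governs both the dissipation and the nonlinearity. It is the critical surface quasi-geostrophic equation on a bounded domain $\Omega\subset\R^2$:
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\qquad
u=\nabla^\perp\Lambda^{-1}\theta,\qquad \theta(0)=\theta_0,
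\end{equation}
where $\Lambda=\cH^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

In the absence of a boundary, global regularity is due to Kiselev, Nazarov and Volberg \cite{KNV} and to Caffarelli and Vasseur \cite{CaV}. On smooth bounded domains, Constantin and Ignatova constructed weak solutions \cite{CI1} and proved interior Lipschitz bounds \cite{CI2}, and Stokols and Vasseur \cite{SV} proved H\"older continuity up to the boundary. Iwabuchi \cite{Iw1,Iw2} studied the half plane and the disc in Besov spaces generated by $\cH$. Global existence and uniqueness of large regular solutions in smooth bounded domains was proved by Constantin, Ignatova and Nguyen \cite{CIN}, who flatten the boundary and extend the equation across it. To our knowledge, no such result has been available for general polygons or convex domains. We prove it for all bounded Lipschitz domains.\\

We now fix the notion of solution. All functions are real valued, and $\cH$ is the self-adjoint operator on $L^2(\Omega)$ given by the form $\int|\nabla f|^2$ on $H^1_0(\Omega)$. We write $(\cdot,\cdot)$ for the inner product and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$.\\

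\noindent{\bf Definition (Solutions).}
\begin{enumerate}
\item[(i)] A \emph{weak solution} of \eqref{sqg} is a weakly continuous map $\theta:[0,\infty)\to L^2(\Omega)$ which belongs to $L^2_{\rm loc}([0,\infty);\cD(\Lambda^{1/2}))$, equals $\theta_0$ at $t=0$, and satisfies
\[
\tfrac{d}{dt}(\theta,\phi)=(\theta u,\nabla\phi)-(\Lambda^{1/2}\theta,\Lambda^{1/2}\phi)
\]
in the sense of distributions for each $\phi\in C_0^\infty(\Omega)$.
\item[(ii)] It is a \emph{Leray--Hopf solution} if, for all $t>0$,
\begin{equation}\label{energy}
\|\theta(t)\|_2^2+2\int_0^t\|\Lambda^{1/2}\theta\|_2^2\,dt'\le\|\theta_0\|_2^2 .
\end{equation}
\item[(iii)] It is \emph{classical} if $\theta$, $\partial_t\theta$ and all space derivatives of $\theta$ are continuous in $(0,\infty)\times\Omega$.
\end{enumerate}

\vspace{3mm}

Two remarks may help the reader. The first concerns the difficulty. At a corner of opening $\pi/\kappa>\pi$, the stream function $\Lambda^{-1}\theta$ generally behaves like $r^\kappa\sin\kappa\varphi$, even for $\theta\in C_0^\infty(\Omega)$. The velocity is then of size $r^{\kappa-1}$. It is unbounded, and it dominates the dissipation at small scales. Thus the problem is supercritical near the boundary, and the theory of drifts in $BMO$ does not apply.

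The second remark concerns the remedy. The next homogeneous harmonic function in that corner has degree $2\kappa$, and $2\kappa>1$. Hence all the unbounded parts of the velocity point in the same direction. Lemma \ref{lem:tan} shows that this persists at every point of a Lipschitz domain, and it leads to a bilinear estimate for Jacobians (Proposition \ref{prop:bil}). With this estimate we construct a barrier which forces $\theta$ to vanish like the square root of the distance to the boundary. Such decay is enough to compensate for the strain of the flow.

Several ingredients come from earlier work. The preservation of a modulus of continuity is the method of \cite{KNV}. Our lower bound for the dissipation of a finite difference follows Constantin and Vicol \cite{CoV} and Constantin, Tarfulea and Vicol \cite{CTV}. Weights depending on the distance to the boundary, and the role of the normal velocity, appear for smooth domains in \cite{CI2,CI3}. The first step of Lemma \ref{lem:tan} is the monotonicity argument of Alt, Caffarelli and Friedman \cite{ACF}.\\

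The result is stated in \S\ref{sec2}. The linear and bilinear estimates are collected in \S\ref{sec3}, and the theorem is proved in \S\ref{sec4}. The limits of the method are discussed in \S\ref{sec5}. The appendix treats data in Besov spaces.

\section{Statement of result}\label{sec2}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, not necessarily simply connected, and put $d(x)=\operatorname{dist}(x,\partial\Omega)$. Since \eqref{sqg} is invariant under $\theta\mapsto\theta(\lambda t,\lambda x)$, we assume $\operatorname{diam}\Omega\le1$. Each boundary point is the vertex of a closed sector disjoint from $\Omega$, whose radius $r_0$ and opening $\varphi_0$ do not depend on the point. We fix numbers $\beta,s,\eta$ with
\begin{equation}\label{exp}
\tfrac12<\beta\le\tfrac34,\qquad \beta(2\pi-\varphi_0)<\pi,\qquad 1<s<2\beta,\qquad \eta=\beta-\tfrac12,
\end{equation}
and define
\[
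q_t=e^{-t\cH}1,\qquad v=\int_0^\infty q_t\,t^{s/2-1}\,dt .
\]
So $v$ is a constant multiple of $\Lambda^{-s}1$. We shall see that
\begin{equation}\label{vd}
c\,d\le v^{1/s}\le C\,d^{\beta/s}\le C\,d^{1/2}.
\end{equation}
Let $Y$ be the space of locally Lipschitz functions on $\Omega$ for which
\[
\|f\|_Y=\|v^{-1/s}f\|_\infty+\|d^{1-\eta}\nabla f\|_\infty<\infty .
\]
By \eqref{vd}, $Y$ contains every Lipschitz function vanishing on $\partial\Omega$, and its elements are in $C^\eta(\overline\Omega)$ and vanish on $\partial\Omega$. It also contains the Besov space $B^1_{\infty,1}(\cH)$ of \cite{IMT}, and hence $\cD(\Lambda^\sigma)$ for every $\sigma>2$ (see the appendix).

\begin{thm}\label{thm}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain.
\begin{itemize}
\item[(i)] For every $\theta_0\in Y$, the problem \eqref{sqg} has a global classical solution $\theta\in C([0,\infty)\times\overline\Omega)$. It satisfies \eqref{energy} with equality, and
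\[
\sup_{t\ge0}\|\theta(t)\|_\infty\le\|\theta_0\|_\infty,\qquad \sup_{t\ge0}\|\theta(t)\|_Y\le C,
\]
where $C$ depends only on $\Omega$ and on a bound for $\|\theta_0\|_Y$.
\item[(ii)] If $\vartheta$ is any Leray--Hopf solution, with data $\vartheta_0\in L^2(\Omega)$, then
\[
\|\vartheta(t)-\theta(t)\|_2\le e^{Ct}\|\vartheta_0-\theta_0\|_2,\qquad t\ge0,
\]
with $C$ as in {\rm(i)}. In particular, $\theta$ is the only Leray--Hopf solution with data $\theta_0$.
\item[(iii)] For every $\theta_0\in L^\infty(\Omega)$ there is a global classical Leray--Hopf solution. For each $t_0>0$, the quantity $\sup_{t\ge t_0}\|\theta(t)\|_Y$ is bounded in terms of $\Omega$, $t_0$ and $\|\theta_0\|_\infty$.
\end{itemize}
\end{thm}

There is no smallness condition on the data or on the Lipschitz constant of the boundary. The theorem covers, for instance, all polygons, all bounded convex domains and all bounded $C^1$ domains.

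\section{Preliminaries}\label{sec3}

Functions on $\Omega$ are extended by zero to $\R^2$. When a point $x$ is fixed, $d$ means $d(x)$. Unless stated otherwise, constants depend only on $\Omega$ and on the choices in \eqref{exp}.

We fix a regularized distance $\tilde d\in C^\infty(\Omega)$ with $cd\le\tilde d\le d$ and $|\nabla^j\tilde d|\le C_jd^{1-j}$. For $0<\mu\le1$ we put $\chi_\mu=\chi(\tilde d/\mu)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $|\nabla\chi_\mu|\le C/d$.

\subsection{The heat semigroup}
Let $p_t(x,y)$ be the kernel of $e^{-t\cH}$, and let $g_t$ be the Gauss kernel of $\R^2$. We use the standard bounds (see \cite[Chapter 6]{Ou})
\begin{equation}\label{gauss}
0\le p_t(x,y)\le g_t(x-y),\qquad |\partial_tp_t(x,y)|\le Ct^{-1}g_{Ct}(x-y).
\end{equation}
Comparison with the disc $B(x,\sqrt{2t})$ gives
\begin{equation}\label{low}
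p_t(x,y)\ge c/t\qquad\text{if }|x-y|^2\le t\le d(x)^2/2 .
\end{equation}
Suppose that $F$ is caloric in $(0,t]\times B(x,r)$, that $|F|\le1$, and that $F$ has zero initial values. Extending $F$ by zero to negative times and using interior estimates, we get
\begin{equation}\label{cal}
|\nabla^jF(t,x)|\le C_jr^{-j}\min\{1,t/r^2\},\qquad j\ge0 .
\end{equation}

\begin{lem}\label{lem:heat}
For $x\in\Omega$, $t>0$ and $f\in L^\infty(\Omega)$ we have
\begin{align}
q_t(x)&\le Ce^{-ct}(d/\sqrt t)^\beta,\label{h1}\\
|\nabla^je^{-t\cH}f(x)|&\le C_jd^{-j}\,e^{-(t+d^2)\cH}|f|(x)\qquad\text{if }t\ge d^2,\label{h2}\\
\int_\Omega p_t(x,y)|x-y|^2dy&\le4\int_0^tq_{t'}(x)\,dt'.\label{h3}
\end{align}
\end{lem}

\begin{proof}
Let $z\in\partial\Omega$ be nearest to $x$, and let $d<r\le r_0$. In $\Omega\cap B(z,r)$ take polar coordinates $(\varrho,\varphi)$ about $z$ with $|\varphi|<\pi-\varphi_0/2$. By \eqref{exp}, $\cos\beta\varphi\ge c$ there. The function
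\[
C(\varrho/r)^\beta\cos\beta\varphi+1-t/r^2-\varrho^2/(4r^2)
\]
is caloric. For large $C$ it is at least $(\varrho/r)^\beta+1-t/r^2$, so it dominates $q_t$ for $t\le r^2$ by the maximum principle. Hence $q_{r^2}(x)\le C(d/r)^\beta$, which is trivial for $r\le d$. For $t>r_0^2$ we use $q_t\le\|q_{t-r_0^2}\|_\infty\,q_{r_0^2}$ and the exponential decay of $\|q_t\|_\infty$. This proves \eqref{h1}.

The bound \eqref{h2} follows from interior estimates and the parabolic Harnack inequality for $e^{-t\cH}|f|$. Finally, $|x-y|^2+4\int_0^tq_{t'}(y)\,dt'$ is a non-negative caloric function of $(t,y)$ with initial value $|x-y|^2$. It therefore dominates $e^{-t\cH}|x-\cdot|^2$, and we take $y=x$.
\end{proof}

\subsection{The dissipation and the velocity}
If $f$ is bounded and of class $C^2$ near $x$, we put
\begin{equation}\label{Lam}
\Lambda f(x)=\frac1{2\sqrt\pi}\int_0^\infty\big(f(x)-e^{-t\cH}f(x)\big)t^{-3/2}\,dt .
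\end{equation}
This agrees with the spectral definition when $f\in\cD(\cH)$. The corresponding operator on $\R^2$ is
\[
\Lambda_0f(x)=\frac1{2\pi}\,{\rm p.v.}\!\int\frac{f(x)-f(z)}{|x-z|^3}\,dz .
\]
For $0<\mu\le1$ we define
\[
U_\mu f=\frac1{\sqrt\pi}\int_\mu^\infty\nabla^\perp e^{-t\cH}f\,\frac{dt}{\sqrt t},\qquad
k_\mu=\frac1{\sqrt\pi}\int_\mu^\infty\nabla^\perp g_t\,\frac{dt}{\sqrt t}.
\]
By the spectral theorem, $\|U_\mu f\|_2\le\|f\|_2$, and $U_\mu f\to\nabla^\perp\Lambda^{-1}f$ in $L^2$ as $\mu\to0$. The kernel $k_\mu$ is smooth and odd, and $|\nabla^jk_\mu(z)|\le C_j|z|^{-2-j}$ uniformly in $\mu$.

\begin{lem}\label{lem:split}
We have $\Lambda f=\Lambda_0f+Tf$ and $U_\mu f=k_\mu*f+W_\mu f$ in $\Omega$, where, for $j\ge0$,
\[
|\nabla^jTf|\le C_jd^{-1-j}\|f\|_\infty,\qquad|\nabla^jW_\mu f|\le C_jd^{\beta-1-j}\|f\|_\infty .
\]
\end{lem}

\begin{proof}
Let $\|f\|_\infty=1$ and $F=g_t*f-e^{-t\cH}f$. Then \eqref{cal} applies with $r=d$. Integration against $t^{-3/2}dt$ gives the bound for $T$.

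The operator $W_\mu$ is obtained by integrating $\nabla^\perp F$ against $t^{-1/2}dt$. The times $t\le d^2$ contribute at most $C_jd^{-j}$ to $|\nabla^jW_\mu f|$. For $t\ge d^2$ we estimate the two terms of $F$ separately. By \eqref{h1}, \eqref{h2} and $|\Omega|\le\pi$,
\[
|\nabla^{j+1}F|\le C_jd^{-1-j}(d/\sqrt t)^\beta(1+t)^{-1}.
\]
Since $\beta<1$, the integral over these times is at most $C_jd^{\beta-1-j}$.
\end{proof}

\subsection{A direction with twice the regularity}
According to \eqref{h1} and \eqref{h2}, the gradient of a function living at scale $r$ is $O(d^{-1}(d/r)^\beta)$. In one direction, which does not depend on the function or on $r$, the exponent doubles.

\begin{lem}\label{lem:tan}
For each $x\in\Omega$ there is a unit vector $\tau=\tau(x)$ with the following property. Let $r\ge d$, and let $f\in C^2(\Omega)\cap C(\overline\Omega)$ vanish on $\partial\Omega$. If $|f|+r^2|\Delta f|\le1$ in $\Omega_r:=\Omega\cap B(x,r)$, then
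\begin{equation}\label{tan}
|\partial_\tau f(x)|\le Cd^{-1}(d/r)^{2\beta}.
\end{equation}
\end{lem}

\begin{proof}
We recall the boundary Harnack principle (see \cite{JK1}). There are $C_1\ge1$ and $r_1>0$ such that the following holds for $z\in\partial\Omega$ and $r\le r_1$. If $f_1\ge0$ and $f_2>0$ are harmonic in $\Omega\cap B(z,r)$ and vanish continuously on $\partial\Omega\cap B(z,r)$, then
\[
\frac{f_1(y')}{f_2(y')}\le C\,\frac{f_1(y)}{f_2(y)}\qquad\text{for }y,y'\in\Omega\cap B(z,r/C_1).
\]
Let $G$ be the Green function of $\Omega$ with a fixed pole $y_0$. We may assume $r_1<\min\{r_0,d(y_0)\}/4$. Choose $\tau$ orthogonal to $\nabla G(x)$, and arbitrarily if $x=y_0$.

In this proof, a function is called admissible in $\Omega_r$ if it is harmonic there, is bounded by $1$, and vanishes continuously on $\partial\Omega\cap B(x,r)$.

\smallskip
\emph{Step 1.} Let $h$ be admissible in $\Omega_R$, where $d\le R\le r_1$, and let $h(x)=0$. We claim that
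\begin{equation}\label{acf}
|\nabla h(x)|\le Cd^{-1}(d/R)^{2\beta}.
\end{equation}
By \eqref{exp} there is $C_0$ such that, for $C_0d\le\varrho\le r_1$, the circle $\partial B(x,\varrho)$ meets $\Omega$ in a set of angular measure at most $\pi/\beta$. By the interior gradient estimate we may assume $R>2C_0d$. We may also assume $\nabla h(x)\ne0$.

The zero extensions of the positive and negative parts $h^\pm$ are continuous and subharmonic in $B(x,R)$. Put
\[
I_\pm(\varrho)=\int_{B(x,\varrho)}|\nabla h^\pm|^2 ,
\]
so that $I_\pm(R/2)\le C$ by Caccioppoli's inequality. Let $\varphi_\pm(\varrho)$ be the angular measure of $\{h^\pm>0\}\cap\partial B(x,\varrho)$. Both are positive by the maximum principle. Green's formula and Wirtinger's inequality give, for almost every $\varrho$,
\[
I_\pm\le\int_{\partial B(x,\varrho)}h^\pm|\partial_\varrho h^\pm|\le\frac{\varrho\,\varphi_\pm}{2\pi}\,I_\pm' .
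\]
Consequently
\[
(\log I_+I_-)'\ge\frac{8\pi}{\varrho(\varphi_++\varphi_-)} .
\]
The right side is at least $4/\varrho$ for all $\varrho$, and at least $8\beta/\varrho$ for $\varrho\ge C_0d$. Since $I_\pm(\varrho)\sim\frac\pi2\varrho^2|\nabla h(x)|^2$ as $\varrho\to0$, we obtain
\[
d^4|\nabla h(x)|^4\le C\,(I_+I_-)(C_0d)\le C(d/R)^{8\beta},
\]
which is \eqref{acf}.

\smallskip
\emph{Step 2.} We show that \eqref{tan} holds if $f$ is admissible in $\Omega_r$ and $d\le r\le2$. If $\min\{r,r_1\}\le4C_1d$, the interior estimate suffices. Otherwise we may replace $r$ by $\min\{r,r_1\}$.

Let $z\in\partial\Omega$ be nearest to $x$. Let $f_1$ be the harmonic function in $\Omega\cap B(z,r/2)$ with boundary values $|f|$, so that $|f|\le f_1\le1$. With $R=r/(4C_1)$, the boundary Harnack principle gives
\[
|f(x)|\,G(y)/G(x)\le Cf_1(y)\le C\qquad\text{for }y\in\Omega_R .
\]
Hence $h=f-f(x)G/G(x)$ is a bounded multiple of an admissible function in $\Omega_R$, and $h(x)=0$. As $\partial_\tau f(x)=\partial_\tau h(x)$, Step 1 applies.

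\smallskip
\emph{Step 3.} Let $f$ be as in the lemma, with $r\le2$. Put $\varrho_j=2^{-j}r$ for $0\le j\le J$, where $d\le\varrho_J<2d$. Let $f_j$ solve $\Delta f_j=\Delta f$ in $\Omega_{\varrho_j}$ with zero boundary values. The maximum principle gives $|f_j|\le4^{-j}$. Near $x$ we write
\[
f=(f-f_0)+\sum_{j=1}^J(f_{j-1}-f_j)+f_J .
\]
Step 2 applies to the harmonic terms, and $|\nabla f_J(x)|\le C4^{-J}/d$ by interior estimates. Since $\beta<1$,
\[
|\partial_\tau f(x)|\le Cd^{-1}\sum_{j=0}^J4^{-j}(d/\varrho_j)^{2\beta}\le Cd^{-1}(d/r)^{2\beta}.
\]
If $r>2$, then $\Omega_r=\Omega$ and $|f|\le r^{-2}$ by the maximum principle. We then apply the case $r=2$ to $r^2f/5$.
\end{proof}

\subsection{The barrier and the bilinear estimate}

\begin{lem}\label{lem:v}
The function $v$ is smooth in $\Omega$ and satisfies
\begin{equation}\label{v1}
cd^s\le v\le Cd^\beta,\qquad|\nabla v|\le Cv/d,\qquad|\partial_\tau v|\le Cd^{s-1}.
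\end{equation}
Moreover, with $c$ independent of $\alpha$,
\begin{equation}\label{v2}
\Lambda v^\alpha\ge c\,v^\alpha/d\qquad\text{for }0<\alpha\le1/s .
\end{equation}
\end{lem}

\begin{proof}
The two bounds on $v$ follow from \eqref{low} and \eqref{h1}. For $t\le d^2$, we apply \eqref{cal} to $1-q_t$ and get $|\nabla^jq_t|\le C_jd^{-j}$ for $j\ge1$. These times contribute at most $Cd^{s-1}$ to $|\nabla v|$.

For $t\ge d^2$ we use \eqref{h2} and the fact that $q_t$ decreases in $t$. We also use Lemma \ref{lem:tan} with $r=\sqrt t$, which is allowed by \eqref{gauss}. This gives
\[
|\nabla^jq_t|\le C_jd^{-j}q_t,\qquad|\partial_\tau q_t|\le Cd^{-1}(d/\sqrt t)^{2\beta}.
\]
Since $s<2\beta$, integration yields \eqref{v1} and the smoothness of $v$.

The monotonicity of $q_t$ also gives $e^{-t\cH}v\le v$. By H\"older's inequality,
\[
e^{-t\cH}v^\alpha\le(e^{-t\cH}v)^\alpha q_t^{1-\alpha}\le v^\alpha q_t^{1-1/s}.
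\]
Thus the integrand in \eqref{Lam} is non-negative. By \eqref{h1} it is at least $\frac12v^\alpha t^{-3/2}$ for $t\ge Cd^2$, and \eqref{v2} follows.
\end{proof}

For $f\in L^\infty(\Omega)$ we introduce the localized supremum
\[
N_f(x)=\operatorname*{ess\,sup}_{y\in\Omega}\,|f(y)|\Big(1+\frac{|x-y|}{d(x)}\Big)^{1-s}.
\]
The next estimate takes the place of \eqref{grad}. It says that, apart from a local singular integral, the velocity across the level curves of $v$ is bounded.

\begin{prop}\label{prop:bil}
Let $f\in L^\infty(\Omega)$, $x\in\Omega$ and $B=B(x,d/2)$. Then, uniformly in $\mu$,
\[
\Big|\Big(U_\mu f(x)-\int_Bk_\mu(x-y)f(y)\,dy\Big)\cdot\nabla v(x)\Big|\le CN_f(x)\,\frac{v(x)}{d}.
\]
\end{prop}

\begin{proof}
Normalize $N_f(x)=1$. In $(0,d^2]\times B$ the function $e^{-t\cH}f-g_t*(f1_B)$ is caloric, is bounded by $C$, and has zero initial values. By \eqref{cal}, its gradient at $x$ is at most $C/d$. For $t\ge d^2$ we have $|\nabla g_t*(f1_B)|\le Cd^2t^{-3/2}$. After integration against $t^{-1/2}dt$, these terms contribute at most $C|\nabla v|\le Cv/d$.

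It remains to bound $\int_{d^2}^\infty|\nabla^\perp f_t\cdot\nabla v|\,t^{-1/2}dt$ at $x$, where $f_t=e^{-t\cH}f$. We use
\begin{equation}\label{jac}
|\nabla^\perp f_t\cdot\nabla v|\le|\partial_\tau f_t|\,|\nabla v|+|\nabla f_t|\,|\partial_\tau v| .
\end{equation}
By \eqref{gauss}, $|f_t|+t|\Delta f_t|\le C(\sqrt t/d)^{s-1}$ in $\Omega\cap B(x,\sqrt t)$. Lemma \ref{lem:tan} and $s<2\beta$ give
\begin{equation}\label{b1}
\int_{d^2}^\infty|\partial_\tau f_t(x)|\,\frac{dt}{\sqrt t}\le\frac Cd\int_{d^2}^\infty\Big(\frac d{\sqrt t}\Big)^{2\beta-s+1}\frac{dt}{\sqrt t}\le C .
\end{equation}
Next, for $t\ge d^2$ we have $|f(y)|\le C(\sqrt t/d)^{s-1}(1+|x-y|^2/t)$. By \eqref{h2}, a shift in $t$, and \eqref{h3},
\begin{equation}\label{b2}
\begin{split}
\int_{d^2}^\infty|\nabla f_t(x)|\,\frac{dt}{\sqrt t}
&\le\frac Cd\int_{d^2}^\infty e^{-t\cH}|f|(x)\,\frac{dt}{\sqrt t}\\
&\le\frac C{d^s}\int_0^\infty\Big(q_t(x)+\frac1t\int_0^tq_{t'}(x)\,dt'\Big)t^{s/2-1}dt\le\frac{Cv(x)}{d^s}.
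\end{split}
\end{equation}
The last step uses Fubini's theorem and $s<2$. Inserting \eqref{b1}, \eqref{b2} and \eqref{v1} into \eqref{jac} completes the proof.
\end{proof}

\subsection{Weighted estimates in $L^2$}

\begin{lem}\label{lem:L2}
The space $Y$ is continuously embedded in $\cD(\Lambda^{1/2})$. If $g\in\cD(\Lambda^{1/2})$, then $\chi_\mu g\to g$ in $\cD(\Lambda^{1/2})$ as $\mu\to0$, and $\|\Lambda^{1/2}(\chi_\mu g)\|_2\le C\|\Lambda^{1/2}g\|_2$. Furthermore,
\begin{equation}\label{tri}
\int_\Omega|g|\,|\nabla\Lambda^{-1}f|\,d^{\eta-1}dx\le C\|\Lambda^{1/2}g\|_2\,\|\Lambda^{1/2-\eta}f\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\|f\|_Y\le1$. Since $|\{d<r\}|\le Cr$, we have
\[
\|f-\chi_rf\|_2+r\|\nabla(\chi_rf)\|_2\le Cr^{1/2+\eta}.
\]
Thus the spectral projection of $f$ onto $\{\Lambda>1/r\}$ has norm at most $Cr^{1/2+\eta}$. This proves the embedding.

Hardy's inequality $\|g/d\|_2\le C\|\nabla g\|_2$ holds on $H_0^1(\Omega)$. It shows that multiplication by $\chi_\mu$ is uniformly bounded on $H_0^1(\Omega)$. By interpolation the same is true on $\cD(\Lambda^{1/2})$, and
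\[
\|d^{-1/2}g\|_2\le C\|\Lambda^{1/2}g\|_2 .
\]
The convergence follows from the density of $C_0^\infty(\Omega)$.

Put $\sigma=\frac12-\eta\in(0,\frac12)$. We use three known facts on Lipschitz domains.
\begin{itemize}
\item $\|d^{-\sigma}F\|_2\le C\|F\|_{H^\sigma(\Omega)}$; see \cite[\S1.4]{Gr}.
\item $\|\psi\|_{H^{1+\sigma}(\Omega)}\le C\|\Delta\psi\|_{H^{\sigma-1}(\Omega)}$ for $\psi\in H_0^1(\Omega)$; see \cite[Theorem 0.5]{JK2}.
\item $\cD(\Lambda^{1-\sigma})=[L^2,H^1_0]_{1-\sigma}=H_0^{1-\sigma}(\Omega)$.
\end{itemize}
With $\psi=\Lambda^{-1}f$, they give
\[
\|d^{-\sigma}\nabla\psi\|_2\le C\|\Lambda f\|_{H^{\sigma-1}}\le C\|\Lambda^\sigma f\|_2 .
\]
Now \eqref{tri} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec4}

\subsection{Approximate solutions}
For $\theta_0\in C_0^\infty(\Omega)$ and $0<\mu\le1$ we consider
\begin{equation}\label{app}
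\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\qquad u=\chi_\mu U_\mu\theta .
\end{equation}
This velocity is not divergence free, but it has the same direction as $U_\mu\theta$.

\begin{lem}\label{lem:app}
The problem \eqref{app} has a solution which belongs to $C^1([0,\infty);\cD(\cH^m))$ for every $m$. It is continuous on $[0,\infty)\times\overline\Omega$, vanishes on $\partial\Omega$, and satisfies $\|\theta(t)\|_\infty\le\|\theta_0\|_\infty$.
\end{lem}

\begin{proof}
The map $\theta\mapsto u$ sends $L^2(\Omega)$ boundedly into each $C^j$, with support in a fixed compact subset of $\Omega$. Use the Galerkin scheme based on the eigenfunctions of $\cH$. The commutator $[\Delta^m,u\cdot\nabla]$ has order $2m$ and compactly supported coefficients. So integration by parts and interior elliptic regularity give, for the Galerkin solutions,
\[
\tfrac d{dt}\|\cH^m\theta\|_2^2\le C_{m,\mu}\|\theta\|_2\,\|\cH^m\theta\|_2^2,\qquad m\ge0 .
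\]
By compactness we obtain a solution of the stated regularity, on an interval whose length depends only on $\mu$ and $\|\theta_0\|_2$.

Elements of $\cD(\cH)$ are continuous on $\overline\Omega$ and vanish on $\partial\Omega$. At a positive maximum, $\nabla\theta=0$ and $\Lambda\theta\ge0$ by \eqref{Lam}. The same applies to $-\theta$. Hence $\|\theta(t)\|_\infty$ does not increase, and the solution can be continued for all time.
\end{proof}

In the next two subsections $\theta$ denotes this solution, and $M=\|\theta_0\|_\infty$. No constant depends on $\mu$. The sign of the velocity plays no role in the estimates, so we are free to replace $\theta$ by $-\theta$.

\subsection{Decay at the boundary}

\begin{lem}\label{lem:c1}
There are $c_1,c_2>0$ with the following property. Let $b=Kv^\alpha$, where $K>0$ and $0<\alpha\le1/s$, and let $\ep>0$. Suppose that at some time $|\theta|\le b+\ep$ in $\Omega$, with equality at a point $x$. If $\alpha N_\theta(x)\le c_1$, then
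\[
\partial_t|\theta|(x)\le-c_2\,b(x)/d .
\]
\end{lem}

\begin{proof}
Assume $\theta(x)>0$. Put $B=B(x,d/2)$ and
\[
m=b+\ep-\theta\ge0,\qquad J=\int_B\frac{m(y)}{|x-y|^3}\,dy .
\]
Since $m(x)=0$, \eqref{Lam} and \eqref{low} give $-\Lambda m(x)\ge cJ$. Since $\Lambda1\ge0$, it follows from \eqref{v2} that
\begin{equation}\label{dis1}
\Lambda\theta(x)\ge c\,\big(b(x)/d+J\big).
\end{equation}
By \eqref{v1}, $|b(y)-b(x)|\le Cb(x)|x-y|/d$ in $B$. As $k_\mu$ is odd,
\[
\Big|\int_Bk_\mu(x-y)\theta(y)\,dy\Big|\le C\int_B\frac{m(y)+|b(y)-b(x)|}{|x-y|^2}\,dy\le C\big(dJ+b(x)\big).
\]
At $x$ we have $\nabla\theta=\alpha b\nabla v/v$ and $b\le N_\theta$. Proposition \ref{prop:bil} therefore yields, at $x$,
\[
|u\cdot\nabla\theta|\le C\alpha\,\frac bd\,(N_\theta+dJ+b)\le C\alpha N_\theta\,\Big(\frac bd+J\Big).
\]
For small $c_1$, this is at most half of the right side of \eqref{dis1}.
\end{proof}

\begin{prop}\label{prop:decay}
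If $|\theta_0|\le Lv^{1/s}$, then $|\theta(t)|\le C_Lv^{1/s}$ for all $t\ge0$.
\end{prop}

\begin{proof}
We have $M\le CL$, and we may assume $M>0$. First take $\alpha=\alpha_1:=\min\{1/s,c_1/M\}$, and choose $K$ such that $|\theta_0|\le b=Kv^\alpha$. The inequality $|\theta|<b+\ep$ holds initially and on $\partial\Omega$. At a first time of equality we would have $\partial_t|\theta|\ge0$ at an interior contact point. This contradicts Lemma \ref{lem:c1}, because $N_\theta\le M$. Letting $\ep\to0$, we get $|\theta|\le C_Lv^{\alpha_1}$.

Put $\gamma=\min\{\alpha_1\beta,s-1\}$. By \eqref{v1}, $|\theta(y)|\le C_L(d(x)+|x-y|)^\gamma$, and so
\begin{equation}\label{small}
N_\theta(x)\le C_L\,d(x)^\gamma .
\end{equation}
Thus $N_\theta\le c_1$ on $\{d\le d_0\}$, where $d_0>0$ depends on $L$. Now take $\alpha=1/s$. Choose $K\ge L$ so large that $Kv^{1/s}>M$ on $\{d\ge d_0\}$. A contact point must then lie in $\{d<d_0\}$, and Lemma \ref{lem:c1} again excludes it.
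\end{proof}

\subsection{The gradient bound}
We write $D_hf(x)=f(x+h)-f(x)$ and put
\[
a=\tilde d^{\,1/2},\qquad\ell=\tilde d^{\,2-\beta},\qquad\omega(\xi)=\delta\log(1+\xi),
\]
\[
\Psi_K(x,h)=a(x)\,\omega\Big(\frac{K|h|}{\ell(x)}\Big).
\]
The constant $\delta\in(0,1)$ is fixed in the next lemma. The length $\ell$ is the scale at which the dissipation balances the strain of $W_\mu\theta$. By \eqref{exp},
\begin{equation}\label{al}
a\le1,\qquad\ell\le d^{2-\beta}\le d,\qquad\ell^2\le ad^2,\qquad a/\ell=\tilde d^{\,\eta-1}.
\end{equation}

If $|\theta|\le Ad^{1/2}$, then $|D_h\theta(x)|\le CAa(x)$ for $|h|\le d(x)/2$. We define $\xi_0$ by $\omega(\xi_0)=CA$. The inequality
\begin{equation}\label{mod}
|D_h\theta(x)|\le\Psi_K(x,h)+\ep\qquad(x\in\Omega,\ |h|\le d(x)/2)
\end{equation}
then holds strictly, unless
\begin{equation}\label{where}
0<K|h|/\ell(x)<\xi_0\qquad\text{and}\qquad CAa(x)\ge\ep .
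\end{equation}
From now on $\ep>0$ is so small that $\ep\int_{|z|<1}|k_\mu|\le1$.

\begin{lem}\label{lem:c2}
One can choose $\delta$ so that, for each $A\ge1$, there are $K_0,c_3>0$ with the following property. Let $K\ge K_0$. Suppose that at some time $|\theta|\le Ad^{1/2}$ and \eqref{mod} holds, with equality at a pair $(x,h)$. Then
\[
\partial_t|D_h\theta(x)|\le-c_3K\,\Psi_K(x,h).
\]
\end{lem}

\begin{proof}
We drop the index $K$, and evaluate $a,\ell,d$ at $x$. Put $\Theta=D_h\theta$ and assume $\Theta(x)>0$. Let $\Gamma\ge2$ be an absolute constant, to be chosen below, and set
\[
\xi=\frac{K|h|}\ell,\qquad R=\frac{\Gamma(1+\xi)\ell}K,\qquad\Psi_0=\Psi(x,h),\qquad P=\Psi_0+\ep=\Theta(x).
\]
Then $|h|\le R/\Gamma$. By \eqref{where}, $R/d$ is as small as we like when $K_0$ is large. Constants written $C$ do not depend on $\delta$, $A$ or $K$. Constants written $C_A$ may depend on $\delta$ and $A$.

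Let $B=B(x,d/4)$. Since $\xi\omega'\le\omega$ and $\xi^2|\omega''|\le\omega$, we have
\begin{gather}
|\nabla_z^j\Psi(z,h)|\le Cd^{-j}\Psi_0\qquad(z\in B,\ j=0,1,2),\label{P1}\\
|\nabla_h\Psi(x,h)|\le\min\{\Gamma\delta/R,\ \Psi_0/|h|\}.\label{P2}
\end{gather}
The pair $(x,h)$ is an interior maximum of $D_h\theta(x)-\Psi(x,h)$. Hence $\nabla\Theta(x)=\nabla_x\Psi$ and $\nabla\theta(x+h)=\nabla_h\Psi$. By \eqref{app} and Lemma \ref{lem:split},
\begin{equation}\label{eq}
-\partial_t\Theta(x)=\Lambda_0\Theta(x)+D_hT\theta(x)+u(x)\cdot\nabla_x\Psi+D_hu(x)\cdot\nabla_h\Psi .
\end{equation}
We introduce
\[
m(z)=\Psi(z,h)+\ep-\Theta(z),\qquad J=\int_B\frac{m(z)}{|x-z|^3}\,dz .
\]
By \eqref{mod}, $m\ge0$ in $B$, and $m(x)=0$.

\smallskip
\emph{Step 1: a lower bound for $J$.} For $R\le r\le d/2$ we have
\[
\omega(Kr/\ell)\le\omega(\xi)+\delta\log(2\Gamma r/R).
\]
Also $|h|/R=\xi/(\Gamma(1+\xi))$ and $\delta\xi/(1+\xi)\le\omega(\xi)$. Thus \eqref{mod} gives
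\begin{equation}\label{osc}
\frac{|h|}R\,\sup_{B(x,r)}|\theta-\theta(x)|\le\frac P\Gamma\Big(1+\log\frac{2\Gamma r}R\Big).
\end{equation}
The symmetric difference of $B(x,R)$ and $B(x+h,R)$ has area at most $CR|h|$. So the mean of $\Theta$ over $B(x,R)$ is at most $CP(1+\log4\Gamma)/\Gamma$. We fix $\Gamma$ so that this is at most $P/4$.

By \eqref{P1}, $\Psi(z,h)+\ep\ge3P/4$ on $B(x,R)$ when $K_0$ is large. The mean of $m$ over this disc is therefore at least $P/2$, and
\begin{equation}\label{J}
J\ge\frac PR\ge\frac{K\Psi_0}{\Gamma(1+\xi_0)\ell}.
\end{equation}

\smallskip
\emph{Step 2: the dissipation.} By \eqref{P1}, the part of $\Lambda_0\Theta(x)$ coming from $B$ is at least $J/(2\pi)-C\Psi_0/d$. Outside $B$, the term containing $\Theta(x)$ is positive. In the other term we move $D_h$ onto the kernel $|x-z|^{-3}1_{B^c}(z)$, whose total variation is $C/d^2$. That term is thus at most $CA|h|/d^2$ in absolute value. By Lemma \ref{lem:split}, $D_hT\theta(x)$ obeys the same bound.

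Now $\Psi_0\ge\delta a|h|/((1+\xi_0)\ell)$, so \eqref{al} gives $|h|/d^2\le C_A\Psi_0/\ell$. Hence
\begin{equation}\label{dis2}
\Lambda_0\Theta(x)+D_hT\theta(x)\ge\frac J{2\pi}-C_A\frac{\Psi_0}\ell .
\end{equation}

\smallskip
\emph{Step 3: the velocity.} Split $k_\mu*\theta(x)$ at the radius $\ell/K$. On the inner part we use the oddness of $k_\mu$, \eqref{mod} and the choice of $\ep$. This gives
\[
|k_\mu*\theta(x)|\le C+CA\log(K/\ell).
\]
Since $d/\ell\ge d^{\beta-1}$, Lemma \ref{lem:split} shows that
\begin{equation}\label{u1}
|U_\mu\theta(x)|\le C_A(\log K)\,d/\ell,\qquad|D_hW_\mu\theta(x)|\le C_A|h|/\ell .
\end{equation}

Next we estimate $D_h(k_\mu*\theta)=k_\mu*\Theta$ at $x$. By oddness, \eqref{P1} and \eqref{J}, the disc $B(x,R)$ contributes at most
\[
C\int_{B(x,R)}\frac{m(z)+\Psi_0|x-z|/d}{|x-z|^2}\,dz\le CRJ .
\]
With $k^R=k_\mu1_{\{|\cdot|>R\}}$, the remaining part equals
\[
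\int_{\R^2}D_hk^R(x-z)\big(\theta(z)-\theta(x)\big)\,dz,
\]
because $D_hk^R$ is integrable and has integral zero. It is bounded by
\[
C\,\frac{|h|}R\sum_{j\ge0}2^{-j}\sup_{B(x,2^{j+1}R)}|\theta-\theta(x)|\le CP+CA\frac{|h|}d .
\]
Here we used \eqref{osc} when $2^{j+1}R\le d/2$, and $|\theta|\le A$ otherwise.

Finally, $D_hu(x)=\chi_\mu(x+h)D_hU_\mu\theta(x)+U_\mu\theta(x)D_h\chi_\mu(x)$. Using $P\le RJ$, \eqref{u1} and $|\nabla\chi_\mu|\le C/d$, we arrive at
\begin{equation}\label{u2}
|D_hu(x)|\le CRJ+C_A(\log K)\,|h|/\ell .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Insert \eqref{dis2}, \eqref{u1} and \eqref{u2} into \eqref{eq}, and use \eqref{P1} and \eqref{P2}. We obtain
\[
-\partial_t\Theta(x)\ge\Big(\frac1{2\pi}-C\Gamma\delta\Big)J-C_A(\log K)\frac{\Psi_0}\ell .
\]
Fix $\delta$ so that $C\Gamma\delta\le1/(4\pi)$. By \eqref{J}, the last term is absorbed when $K_0$ is large. Since $\ell\le1$, the lemma follows.
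\end{proof}

\begin{prop}\label{prop:Y}
If $\|\theta_0\|_Y\le L$, then $\|\theta(t)\|_Y\le C_L$ for all $t\ge0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:decay} and \eqref{vd}, $|\theta|\le Ad^{1/2}$ for all time, with $A$ depending on $L$. For a pair satisfying \eqref{where}, we have by \eqref{al}
\[
|D_h\theta_0(x)|\le CL|h|\,\frac a\ell,\qquad\Psi_K(x,h)\ge\frac{\delta K}{1+\xi_0}\,|h|\,\frac a\ell .
\]
So we can fix $K\ge K_0$, depending only on $L$, such that \eqref{mod} holds strictly at $t=0$.

By \eqref{where}, the inequality can fail to be strict only for $x$ in a compact subset of $\Omega$. If it did, there would be a first time of equality, and then $\partial_t|D_h\theta(x)|\ge0$ at a contact pair. This contradicts Lemma \ref{lem:c2}. Letting $\ep\to0$ and then $h\to0$, we find $|\nabla\theta|\le\delta Ka/\ell\le C_Ld^{\eta-1}$.
\end{proof}

\subsection{Existence}\label{sub:ex}
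Let $\theta_0\in Y$. By mollifying $\chi_\mu\theta_0$ at a sufficiently small scale, we obtain data in $C_0^\infty(\Omega)$ which are bounded in $Y$, are bounded by $\|\theta_0\|_\infty$, and converge uniformly to $\theta_0$. Let $\theta^\mu$ be the corresponding solutions of \eqref{app}.

By Proposition \ref{prop:Y}, they are bounded in $Y$, and hence in $C^\eta(\overline\Omega)$, uniformly in $t$ and $\mu$. For each $\phi\in C_0^\infty(\Omega)$, the equation shows that $\frac d{dt}(\theta^\mu,\phi)$ is uniformly bounded. So a subsequence converges uniformly on $[0,T]\times\overline\Omega$ for every $T$. The limit $\theta$ obeys the bounds in (i), and the velocities converge in $L^2$. On the support of $\phi$ they are divergence free for small $\mu$. In view of Lemma \ref{lem:L2}, $\theta$ is a weak solution.

For higher regularity we use Silvestre's estimate \cite[Theorem 1.1]{Si}. Let $f$ be bounded on $[-1,0]\times\R^2$ and satisfy $\partial_tf+b\cdot\nabla f+\Lambda_0f=F$ in $[-1,0]\times B_1$. Then
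\[
\sup_{t\ge-1/2}\|f\|_{C^{1,1/2}(B_{1/2})}\le C\Big(\|f\|_{L^\infty}+\sup_t\|F\|_{C^{1/2}(B_1)}\Big),
\]
where $C$ depends only on $\sup_t\|b\|_{C^{1/2}(B_1)}$.

Suppose that $\theta^\mu$ is bounded in $C^{j,1/2}$ in the space variable, on compact subsets of $(0,\infty)\times\Omega$ and uniformly in $\mu$. This is true for $j=0$. The velocity $u^\mu$ then has the same property, by Lemma \ref{lem:split} and the uniform H\"older estimates for the odd kernels $k_\mu$. Take $\zeta\in C_0^\infty(\Omega)$ equal to $1$ near a small closed disc, and let $\partial^j$ be a derivative of order $j$. In that disc, $f=\partial^j(\zeta\theta^\mu)$ satisfies the above equation with $b=u^\mu$ and
\[
F=-[\partial^j,u^\mu\cdot\nabla]\theta^\mu-\partial^j\Lambda_0\big((1-\zeta)\theta^\mu\big)-\partial^jT\theta^\mu ,
\]
which is bounded in $C^{1/2}$. After rescaling, we obtain the bound for $j+1$.

Hence all space derivatives of $\theta$ are continuous for $t>0$. By Lemma \ref{lem:split}, so are $u$ and $\Lambda\theta$, and therefore $\partial_t\theta$. Thus $\theta$ is classical. This proves (i), except for the energy equality.

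\subsection{Energy equality and uniqueness}
Let $\vartheta$ be any weak solution, with velocity $\tilde u$. We test its equation with $\chi_\mu\theta$ on $[t_1,t]$, where $t_1>0$, and use the equation for $\theta$. This gives
\begin{align*}
\big[(\vartheta,\chi_\mu\theta)\big]_{t_1}^t
={}&\int_{t_1}^t\!\int_\Omega\big\{\chi_\mu\vartheta\,(\tilde u-u)\cdot\nabla\theta+\vartheta\theta\,\tilde u\cdot\nabla\chi_\mu\big\}\\
&-\int_{t_1}^t\big\{(\Lambda^{1/2}\vartheta,\Lambda^{1/2}(\chi_\mu\theta))+(\Lambda^{1/2}(\chi_\mu\vartheta),\Lambda^{1/2}\theta)\big\}.
\end{align*}
We have $|\nabla\theta|+|\theta\nabla\chi_\mu|\le Cd^{\eta-1}$, and $\nabla\chi_\mu\to0$ pointwise. By Lemma \ref{lem:L2} and dominated convergence, we may let $t_1\to0$ and $\mu\to0$. The result is
\begin{equation}\label{cross}
\big[(\vartheta,\theta)\big]_0^t+2\int_0^t(\Lambda^{1/2}\vartheta,\Lambda^{1/2}\theta)=\int_0^t\!\int_\Omega\vartheta\,(\tilde u-u)\cdot\nabla\theta .
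\end{equation}
The choice $\vartheta=\theta$ gives the energy equality.

Now let $\vartheta$ be a Leray--Hopf solution, and put $w=\vartheta-\theta$. Since $|\theta\nabla\theta|\le Cd^{\eta-1/2}\in L^2(\Omega)$, we have $\theta^2\in H_0^1(\Omega)$. Hence $\int_\Omega\theta\,\nabla^\perp\Lambda^{-1}w\cdot\nabla\theta=0$, and the first factor $\vartheta$ on the right of \eqref{cross} can be replaced by $w$.

Add \eqref{energy} for $\vartheta$ and for $\theta$, subtract twice \eqref{cross}, and apply \eqref{tri}. We get
\[
\|w(t)\|_2^2+2\int_0^t\|\Lambda^{1/2}w\|_2^2\le\|w(0)\|_2^2+C\int_0^t\|\Lambda^{1/2}w\|_2^{2-2\eta}\|w\|_2^{2\eta}.
\]
Young's inequality and Gronwall's lemma prove (ii).

\subsection{Bounded data}
We first show that the solutions of \eqref{app} satisfy
\begin{equation}\label{smooth}
\sup_{t\ge3t_0}\|\theta(t)\|_Y\le C(M,t_0),\qquad0<t_0\le1 .
\end{equation}
We repeat the three contact arguments with time dependent barriers. Each barrier is infinite at $t=0$, except on $\partial\Omega$ or at $h=0$. By uniform continuity of $\theta$ and the presence of $\ep$, no contact occurs for small $t>0$.

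First take $b=Kt^{-\alpha s}v^\alpha$ with $\alpha=\alpha_1$. At a contact point $b\le M$, and so $d\le Ct(M/K)^{1/(\alpha s)}$ by \eqref{v1}. For large $K$, Lemma \ref{lem:c1} gives
\[
\partial_t|\theta|\le-c_2b/d<-\alpha s\,b/t=\partial_tb ,
\]
which is impossible at a first contact. Hence \eqref{small} holds for $t\ge t_0$, with a constant depending on $M$ and $t_0$.

Move the origin of time to $t_0$, and repeat this with $\alpha=1/s$ on $(0,t_0]$. For large $K$, contact points satisfy $d\le CMt/K\le d_0$, so Lemma \ref{lem:c1} applies. We obtain $|\theta|\le Cv^{1/s}$ at the original time $2t_0$. By Proposition \ref{prop:decay}, such a bound holds at all later times.

Move the origin to $2t_0$, and use $\Psi_{K/t}$ on $(0,t_0]$, with $K\ge K_0$ and $c_3K>1$. At a contact pair, Lemma \ref{lem:c2} gives
\[
\partial_t|D_h\theta|<-\Psi_{K/t}/t\le\partial_t\Psi_{K/t},
\]
which is again impossible. Thus $\|\theta\|_Y\le C(M,t_0)$ at the original time $3t_0$, and Proposition \ref{prop:Y} gives \eqref{smooth}.

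The bound \eqref{smooth} passes to the limit $\mu\to0$. Given $\theta_0\in L^\infty(\Omega)$, choose $\theta_0^j\in C_0^\infty(\Omega)$ with $\|\theta_0^j\|_\infty\le\|\theta_0\|_\infty$ and $\theta_0^j\to\theta_0$ in $L^2$. The corresponding solutions from (i) satisfy \eqref{smooth}, \eqref{energy} and the interior estimates of \S\ref{sub:ex}, uniformly in $j$.

As in \S\ref{sub:ex}, a subsequence converges uniformly on compact subsets of $(0,\infty)\times\overline\Omega$. It also converges weakly in $L^2$, uniformly on bounded time intervals. The limit is a classical weak solution with data $\theta_0$, and \eqref{energy} follows by lower semicontinuity. This proves (iii), and Theorem \ref{thm} is established. \qed

\section{A final remark}\label{sec5}

The inequality $\beta>1/2$ enters three times. It allows a choice of $s\in(1,2\beta)$ in Proposition \ref{prop:bil}. It gives the decay $d^{1/2}$ in \eqref{vd}. It also makes $\eta$ positive, so that \eqref{tri} is subcritical. All three uses degenerate together at the tip of a slit, where the boundary exponent equals $1/2$. Domains with slits or inward cusps are therefore not covered.

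We do not claim that the exponent $\eta$ is optimal. Nor do we prove uniqueness for data which are merely bounded. For the solution in (iii), part (ii) gives uniqueness of the evolution starting from any positive time.

\appendix
\section{Data in Besov spaces}

Let $\psi(\cH)$ and $\phi_j(\sqrt\cH)$, $j\ge1$, be the Littlewood--Paley operators of \cite{IMT}. Put $f_0=\psi(\cH)f$ and $f_j=\phi_j(\sqrt\cH)f$, so that
\[
\|f\|_{B^1_{\infty,1}(\cH)}=\sum_{j\ge0}2^j\|f_j\|_\infty .
\]
We use the multiplier bound \cite[Proposition 3.3]{IMT}: for a Schwartz function $\phi$ and $1\le p\le\infty$,
\[
\|\phi(r^2\cH)\|_{L^p\to L^\infty}\le Cr^{-2/p},\qquad r>0 .
\]
The case $p=2$ shows that $\cD(\Lambda^\sigma)\subset B^1_{\infty,1}(\cH)$ for $\sigma>2$.

\begin{lem}
The space $B^1_{\infty,1}(\cH)$ is continuously embedded in $Y$.
\end{lem}

\begin{proof}
Let $r=2^{-j}$. By the multiplier bound with $p=\infty$, we can write $f_j=e^{-r^2\cH}F_j$ with $\|F_j\|_\infty\le C\|f_j\|_\infty$. Since $q_t$ decreases in $t$ and $q_t\le1$, we have $v\ge cr^sq_{r^2}\ge c(rq_{r^2})^s$. Hence
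\[
|f_j|\le C\|f_j\|_\infty\,q_{r^2}\le C2^j\|f_j\|_\infty\,v^{1/s}.
\]
If $r\le d$, interior estimates give $|\nabla f_j|\le C2^j\|f_j\|_\infty$. If $r\ge d$, then \eqref{h1} and \eqref{h2} give
\[
|\nabla f_j|\le Cd^{-1}(d/r)^\beta\|f_j\|_\infty\le C2^j\|f_j\|_\infty\,d^{\beta-1}.
\]
Thus $\|f_j\|_Y\le C2^j\|f_j\|_\infty$, and we sum over $j$.
\end{proof}

\end{document}
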